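\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\Q{\mathbb{Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\SL}{\mathrm{SL}}

\title[K-semistability and singularities of semistable hypersurfaces]{On the K-semistability and the singularities of semistable projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an arbitrary hypersurface of degree $d$ in $\PP^N_k$, in any characteristic. We show that, for $0<c\le (N+1)/(Nd)$, the hypersurface $H$ is semistable in the sense of geometric invariant theory if and only if the pair $(\PP^N_k,cH)$ is K-semistable. This range is optimal for even $d$. For odd $d>N$ we prove the same equivalence up to the optimal value $(N+1)/(Nd-N-1)$. Over $\C$, this locates the first wall of the K-moduli spaces of these pairs in every dimension. We also obtain a converse to Lee's criterion: the log canonical threshold of a semistable hypersurface is at least $1/\lfloor d/2\rfloor$. Finally we show that the stability threshold of a singular $\Q$-Fano degeneration of $\PP^N_\C$ is at most $1-1/N$, which is optimal. The proofs rest on a comparison, obtained from the Cartier operator, between a divisorial valuation and the one-parameter subgroup defined by its values on linear forms.
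\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{} We work over an algebraically closed field $k$ of arbitrary characteristic. Let $N\ge2$ and $d\ge2$ be integers, and let $H\subset\PP^N_k$ be the hypersurface defined by a nonzero form $F$ of degree $d$ in $R:=k[X_0,\dots,X_N]$. It may be reducible or non-reduced. The words \emph{semistable}, \emph{polystable} and \emph{stable} refer to the action of $\SL_{N+1,k}$ on $R_d$.

Criteria due to Lee \cite{Lee08}, Mordant \cite{Mordant23} and Park \cite{Park25} show that $H$ is semistable when its singularities are mild enough. In this paper we characterize semistability by inequalities on all the multiplicities of $H$, including the infinitely near ones, and we determine how strong these inequalities can be taken.

A \emph{divisor over} $\PP^N_k$ is a prime divisor $E$ in a normal variety $W$ equipped with a birational morphism $\pi:W\to\PP^N_k$. For a nonzero form $G$, let $\ord_E G$ be the coefficient of $E$ in the pull-back of the divisor $(G=0)$, and put $\ord_E0=\infty$. The \emph{log discrepancy} $A(E)$ is one plus the order along $E$ of the Jacobian of $\pi$. The \emph{mean order} of forms along $E$ is:
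$$
S(E):=\limsup_{m\to\infty}\frac{1}{m\dim R_m}\sum_{j\ge1}\dim\{G\in R_m : \ord_E G\ge j\}.
$$
For a real number $c$, we put:
\begin{equation}\label{defbeta}
\beta_c(E):=A(E)-c\,\ord_E F-(N+1-cd)\,S(E).
\end{equation}
We call the pair $(\PP^N_k,cH)$ \emph{K-semistable} if $\beta_c(E)\ge0$ for every $E$. We call it \emph{uniformly K-stable} if there is $\eta>0$ such that $\beta_c(E)\ge\eta\,S(E)$ for every $E$. In characteristic zero, when $c$ is rational and $0\le cd<N+1$, these are the usual notions, by the valuative criterion of Fujita and Li (\cite{Fujita19}, \cite{Li17}, \cite{BJ20}).

Finally we define:
$$
c_{N,d}:=\begin{cases}
\dfrac{N+1}{Nd-N-1}&\mbox{if $d$ is odd and $d\ge N+1$,}\\[3mm]
\dfrac{N+1}{Nd}&\mbox{otherwise.}
\end{cases}
$$

\begin{theorem}\label{MainThm}
\begin{enumerate}
\item For $0<c\le c_{N,d}$, the hypersurface $H$ is semistable if and only if the pair $(\PP^N_k,cH)$ is K-semistable.
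\item For $0<c<c_{N,d}$, the hypersurface $H$ is stable if and only if the pair $(\PP^N_k,cH)$ is uniformly K-stable.
\item Assume that $d$ is even or that $d\ge N+1$. Then there exist a semistable hypersurface of degree $d$ and a divisor $E$ such that $\beta_c(E)<0$ for every $c>c_{N,d}$.
\end{enumerate}
\end{theorem}

The optimal constant is thus determined except when $d$ is odd and at most $N$. In that case we only bound it; see \ref{oddFano}.

The same method controls the log canonical threshold:
$$
\lct(\PP^N_k,H):=\inf_E \frac{A(E)}{\ord_E F}.
$$
Lee's invariant $I(\PP^N_k,H)$ is the same infimum, restricted to the weighted blow-ups in \emph{linear} coordinates. By the Hilbert--Mumford criterion, $H$ is semistable exactly when $I(\PP^N_k,H)\ge (N+1)/d$; see \cite[5.1]{Mordant23}.

\begin{theorem}\label{ThmLct}
Every hypersurface $H$ of degree $d$ satisfies:
$$
\min\Big(I(\PP^N_k,H),\frac1{\lfloor d/2\rfloor}\Big)\le\lct(\PP^N_k,H)\le I(\PP^N_k,H).
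$$
In particular, if $H$ is semistable, then:
\begin{equation}\label{lctss}
\lct(\PP^N_k,H)\ge\frac1{\lfloor d/2\rfloor}.
\end{equation}
The bound \eqref{lctss} is attained when $d$ is even or $d\ge N+1$.
\end{theorem}

\subsection{} Here are some special cases and consequences.

\subsubsection{} For plane curves, $c_{2,d}$ equals $3/(2d)$ for even $d$ and $3/(2d-3)$ for odd $d$. For quartic surfaces, $c_{3,4}=1/3$. Over $\C$, these values were found by Ascher, DeVleming and Liu (\cite{ADL24}, \cite{ADL23}) through a study of the degenerations of $\PP^2$ and $\PP^3$. Theorem \ref{MainThm} recovers them without any classification.

\subsubsection{} Over $\C$, the K-semistable limits of the pairs $(\PP^N,cH)$ have a moduli space, which changes when $c$ crosses certain walls. Theorem \ref{MainThm} shows that there is no wall before $c_{N,d}$.

\begin{corollary}\label{CorModuli}
Assume that $k=\C$, and let $c$ be a rational number with $0<c<c_{N,d}$.
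\begin{enumerate}
\item The hypersurface $H$ is polystable if and only if $(\PP^N,cH)$ is K-polystable, that is, if and only if this pair has a weak K\"ahler--Einstein metric.
\item Let $(Y,cD)$ be a K-semistable log Fano pair which is the special fiber of a $\Q$-Gorenstein family, over a smooth pointed curve, whose other fibers are of the form $(\PP^N,cH_t)$ with $\deg H_t=d$. Then $Y\simeq\PP^N$.
\end{enumerate}
\end{corollary}

In this range the K-moduli space therefore parametrizes exactly the polystable hypersurfaces. By Part (3) of Theorem \ref{MainThm}, the first wall is $c_{N,d}$ when $d$ is even or $d\ge N+1$. Plane cubics are an exception only because, for them, $c_{2,3}=1$ is the end of the log Fano range.

\subsubsection{} Letting $d$ grow, we get a statement in which no hypersurface appears. We write $\delta(Y)$ for the stability threshold of a $\Q$-Fano variety $Y$, so that $\delta(\PP^N)=1$; see \cite{BJ20}.

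\begin{corollary}\label{CorGap}
Let $Y$ be a complex $\Q$-Fano variety admitting a $\Q$-Gorenstein smoothing to $\PP^N$. If $Y\not\simeq\PP^N$, then:
$$
\delta(Y)\le 1-\frac1N.
$$
Equality holds for the hypersurface $(Q(X_0,\dots,X_N)=0)$ in $\PP(1^{N+1},2)$, where $Q$ is a non-degenerate quadratic form.
\end{corollary}

\subsubsection{} Let us describe the method. A divisor $E$ over $\PP^N_k$ filters the space of linear forms, and so defines a one-parameter subgroup of $\SL_{N+1,k}$. The Hilbert--Mumford criterion controls the part of $\ord_EF$ which is seen by this subgroup. Our main tool, Proposition \ref{KeyProp}, bounds the remaining part in terms of $A(E)$ and $S(E)$. It comes from the following observation: in characteristic $p$, the iterated Cartier operator sends forms of a suitable large degree to \emph{linear} forms, and on linear forms nothing remains.

Several ingredients are borrowed. Passing to initial monomials in order to bound log canonical thresholds is an idea of de Fernex, Ein and Musta\c t\u a \cite{dFEM04}. The relation between the Cartier operator and discrepancies is the one used by Hara and Watanabe \cite{HW02}. The choice of the test monomial in Lemma \ref{LemLeading} is in the spirit of the F-thresholds of parameter ideals \cite{HMTW08}. Lemma \ref{LemWeights} produces a supporting hyperplane for a concave transform in the sense of Boucksom and Chen \cite{BC11}.

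Sections \ref{secHM} to \ref{secProof} contain the proofs of Theorems \ref{MainThm} and \ref{ThmLct}. They use neither resolution of singularities nor the theory of K-stability. That theory is needed only for the two corollaries, which are derived in an appendix (Section \ref{secApp}).

\subsection{} Sufficient conditions for semistability have been given in terms of the log canonical threshold \cite{Lee08}, of multiplicities and of the dimension of the singular locus (\cite{Mordant23}, \cite{He25}), and, over $\C$, of the minimal exponent \cite{Park25}. In the opposite direction, Park proves that semistable complex cubics of dimension at least two have canonical singularities. For complex cubics, semistability is now known to be equivalent to the K-semistability of the cubic itself; see \cite{LiuXu26} and the works of Kong--Shen--Zhao--Zhao and Pan--Wu discussed there. We are not aware of an earlier optimal bound on the singularities of semistable hypersurfaces of arbitrary dimension and large degree.

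Over $\C$, Ascher, DeVleming and Liu \cite[Theorem 1.4]{ADL24} prove that the semistability of $H$ is equivalent to the K-semistability of $(\PP^N,cH)$ for $c$ smaller than a constant which is not explicit; see also Zhou \cite{Zhou}. Gallardo, Martinez-Garcia and Spotti \cite{GMS21} obtain an explicit range, smaller than ours, under the conjectural gap for the local volumes of singularities. For hyperplane arrangements the equivalence holds throughout the log Fano range, by a theorem of Fujita \cite{Fujita21}. Corollary \ref{CorGap} may be compared with the work of H\"oring and Peternell \cite{HP24}, who characterize $\PP^N$ among its klt degenerations by the semistability of the tangent sheaf.

\section{The Hilbert--Mumford criterion and divisors over projective space}\label{secHM}

\subsection{Weights and the Hilbert--Mumford criterion}\label{weights}

Fix linear coordinates $X_0,\dots,X_N$ and a vector $u\in\N^{N+1}$, and put $|u|:=\sum u_i$. For a nonzero form $G=\sum g_\nu X^\nu$, we define its \emph{weight} and its \emph{initial form} by:
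$$
\wt_uG:=\min\{u\cdot\nu : g_\nu\ne0\},\qquad \ini_uG:=\sum_{u\cdot\nu=\wt_uG}g_\nu X^\nu.
$$
They satisfy $\wt_u(GG')=\wt_uG+\wt_uG'$ and $\ini_u(GG')=\ini_uG\cdot\ini_uG'$. We put:
$$
h(u):=\frac{d\,|u|}{N+1}-\wt_uF.
$$
In the notation of \cite{Mordant23}, we have $(N+1)h(u)=\deg_\alpha F$, where $\alpha_i:=|u|-(N+1)u_i$. The number $h(u)$ is unchanged when a constant is added to all the $u_i$. The Hilbert--Mumford criterion \cite[Theorem 2.1]{MFK94} reads as follows.

\begin{proposition}\label{HM}
The hypersurface $H$ is semistable (resp. stable) if and only if $h(u)\ge0$ (resp. $h(u)>0$) for all linear coordinates and all non-constant $u\in\N^{N+1}$.
\end{proposition}

When $h(u)=0$, the form $\ini_uF$ is the limit of $F$ under a one-parameter subgroup of $\SL_{N+1,k}$, and so lies in the closure of the orbit of $F$.

Suppose that $u$ is primitive and that $\min u_i=0$. Then $\wt_u=\ord_{E_u}$ for a toric divisor $E_u$ over $\PP^N_k$, given by the weighted blow-up with weights $u$, and $A(E_u)=|u|$. By symmetry, every $w\in\R^{N+1}$ satisfies:
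\begin{equation}\label{average}
\sum_{\nu\in\N^{N+1},\ |\nu|=m}w\cdot\nu=\frac{m\dim R_m}{N+1}\sum_{i=0}^N w_i.
\end{equation}
Hence:
\begin{equation}\label{toric}
S(E_u)=\frac{|u|}{N+1}>0\quad\mbox{and}\quad\beta_c(E_u)=c\,h(u).
\end{equation}
Lee's invariant $I(\PP^N_k,H)$ is the infimum of $|u|/\wt_uF$ over all coordinates and all such $u$.

\subsection{The linear part of a divisor}\label{linearpart}

From now on, $E$ is an arbitrary divisor over $\PP^N_k$. We choose linear coordinates adapted to the filtration of $R_1$ by $\ord_E$. This means that, with $u_i:=\ord_EX_i$, we have:
\begin{equation}\label{adapted}
\ord_E\Big(\sum_i\lambda_iX_i\Big)=\min\{u_i:\lambda_i\ne0\}.
\end{equation}
Since linear forms have no base point, we may assume that $u_0=0$. The vector $u$ may be zero.

The \emph{excess} of a nonzero form $G$ is:
$$
e(G):=\ord_EG-\wt_uG.
$$
It is a non-negative integer, it is additive on products, and it vanishes on linear forms. We also introduce the three numbers:
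$$
a:=A(E)-|u|,\qquad s:=(N+1)S(E)-|u|,\qquad b:=a-s=\beta_0(E).
$$
(The finiteness of $S(E)$ is well known, and also follows from Lemma \ref{LemWeights}.) With this notation, \eqref{defbeta} becomes:
\begin{equation}\label{decomp}
\beta_c(E)=c\,h(u)+b-c\Big(e(F)-\frac{d\,s}{N+1}\Big).
\end{equation}

\begin{lemma}\label{LemBasis}
There are bases $\mathcal B_m$ of the spaces $R_m$ such that the forms $\ini_uG$, $G\in\mathcal B_m$, are linearly independent, and such that:
$$
\frac{s}{N+1}=\limsup_{m\to\infty}\frac1{m\dim R_m}\sum_{G\in\mathcal B_m}e(G).
$$
\end{lemma}

\begin{proof}
Two filtrations of a finite-dimensional vector space admit a common adapted basis. Let $\mathcal B_m$ be adapted to the filtrations of $R_m$ by $\ord_E$ and by $\wt_u$. The sum in the definition of $S(E)$ is then $\sum_{G\in\mathcal B_m}\ord_EG$. The initial forms of the elements of $\mathcal B_m$ of a given weight form a basis of the span of the monomials of that weight. So they are linearly independent, and $\sum_{G\in\mathcal B_m}\wt_uG=\sum_{|\nu|=m}u\cdot\nu$. We conclude by \eqref{average}.
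\end{proof}

For $j,m\in\N$, let $J_{j,m}\subset R_m$ be the linear span of the forms $\ini_uG$, where $G\in R_m\setminus\{0\}$ and $e(G)\ge j$. These subspaces satisfy:
\begin{equation}\label{mult}
J_{0,m}=R_m\quad\mbox{and}\quad J_{j,m}\cdot J_{j',m'}\subset J_{j+j',m+m'}.
\end{equation}

\section{Excess and log discrepancy: an upper bound}\label{secKey}

\subsection{} We keep the notation of \ref{linearpart}, and we put:
$$
\rho:=\min(b,a/2).
$$

\begin{proposition}\label{KeyProp}
We have $\rho\ge0$. Let $G$ be a nonzero form of degree $m$, and let $\mu\ge0$ be the multiplicity of $\ini_uG$ at some point of $\PP^N(k)$. If $3\mu\le m$, then:
\begin{equation}\label{KeyIneq}
e(G)\le(m-3\mu)\,\rho+\mu\,a.
\end{equation}
\end{proposition}

The proof takes three lemmas. In the first one, $k$ has characteristic $p>0$.

Recall that the Cartier operator $C$ acts on the rational differential forms of top degree on a smooth $k$-variety of dimension $n$, and that it depends only on the function field. In local coordinates $z_1,\dots,z_n$, with $dz:=dz_1\wedge\dots\wedge dz_n$ and $\mathbf1:=(1,\dots,1)$, it is the additive map given by:
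$$
C(f^p\,z^{\gamma-\mathbf1}\,dz)=\begin{cases}f\,z^{\gamma/p-\mathbf1}\,dz&\mbox{if }\gamma\in p\Z^n,\\0&\mbox{if }\gamma\in\Z^n\setminus p\Z^n;\end{cases}
$$
see \cite[1.3]{BK05}. Every regular function is locally a sum of terms $f^pz^\gamma$ with $f$ regular and $\gamma\in\N^n$. Taking coordinates at a general point of $E$ such that $E=(z_1=0)$, we see that every rational $N$-form $\omega$ on $W$ satisfies:
\begin{equation}\label{CartierOrd}
\ord_E(C\omega)+1\ge\frac{\ord_E\omega+1}{p}.
\end{equation}

\begin{lemma}\label{LemCartier}
Assume that $k$ has characteristic $p>0$. Let $q=p^r$ and $m_q:=(N+1)(q-1)+q$, and let $Y_0,\dots,Y_N$ be any linear coordinates. If the monomial $Y_0^{q}(Y_0\cdots Y_N)^{q-1}$ occurs in some element of $J_{j,m_q}$, then $j\le(q-1)\,a$.
\end{lemma}

\begin{proof}
For $G\in R_{m_q}$, define $T(G)$ by the equality $C^r(G\,dX)=T(G)\,dX$ on $\A^{N+1}_k$. Explicitly, $T(G)$ is the linear form $\sum_i\gamma_i^{1/q}X_i$, where $\gamma_i$ is the coefficient of $X_i^q(X_0\cdots X_N)^{q-1}$ in $G$. The kernel of $T$ is a linear subspace. It does not depend on the choice of linear coordinates, because $C$ is intrinsic.

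The hypothesis therefore shows that $T$ does not vanish on $J_{j,m_q}$. So there is $G\in R_{m_q}$ with $e(G)\ge j$ and $T(\ini_uG)\ne0$. For this form $G$ and some index $i$, we have:
\begin{equation}\label{wtG}
\gamma_i\ne0\quad\mbox{and}\quad\wt_uG=(q-1)|u|+q\,u_i.
\end{equation}
By \eqref{adapted}, it follows that $\ord_ET(G)\le u_i$.

Put $x_l:=X_l/X_0$ for $1\le l\le N$. Since $u_0=0$, the form $G(1,x)\,dx$ has order $\ord_EG+A(E)-1$ along $E$, and likewise for $T(G)$. In a monomial of degree $m_q$, if the exponents of $X_1,\dots,X_N$ are congruent to $-1$ modulo $q$, then so is the exponent of $X_0$. Consequently:
$$
C^r\big(G(1,x)\,dx\big)=T(G)(1,x)\,dx.
$$
Applying \eqref{CartierOrd} $r$ times, we get:
$$
\ord_EG+A(E)\le q\,\big(\ord_ET(G)+A(E)\big)\le q\,\big(u_i+A(E)\big).
$$
Together with \eqref{wtG}, this gives $j\le e(G)\le(q-1)(A(E)-|u|)$.
\end{proof}

\subsection{} The characteristic of $k$ is now arbitrary. Let $Y_0,\dots,Y_N$ be any linear coordinates, unrelated to the $X_i$. For a nonzero form $P$, we denote by $\nu(P)\in\N^{N+1}$ the exponent of its largest monomial in these coordinates, for the lexicographic order with $Y_0>\dots>Y_N$. We have $\nu(PP')=\nu(P)+\nu(P')$.

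\begin{lemma}\label{LemLeading}
If $P$ is a nonzero element of $J_{j,m}$ and $\nu=\nu(P)$, then:
$$
j\le a\,\max(\nu_0/2,\nu_1,\dots,\nu_N).
$$
In particular, taking $P=Y_0$ and $j=0$, we have $a\ge0$.
\end{lemma}

\begin{proof}
If $m=0$, then $j=0$ and there is nothing to prove. So we assume that the maximum, which we denote by $M$, is positive.

Suppose first that $k$ has characteristic $p>0$. For $q=p^r$, put $l:=\lfloor(q-1)/M\rfloor$. The monomial $Y^{l\nu}$ divides $Y_0^q(Y_0\cdots Y_N)^{q-1}$. By \eqref{mult}, the product of $P^l$ with the quotient belongs to $J_{lj,m_q}$, and its largest monomial is $Y_0^q(Y_0\cdots Y_N)^{q-1}$. Lemma \ref{LemCartier} gives $lj\le(q-1)a$. Dividing by $q-1$ and letting $q$ go to infinity, we obtain $j\le aM$.

Suppose now that $k$ has characteristic zero. Write $P$ as a finite sum $\sum_t\ini_uG_t$ with $e(G_t)\ge j$. After shrinking $W$ around the generic point of $E$, we may assume the following:
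\begin{itemize}
\item $W$ is smooth and affine, and $E$ is a smooth divisor defined by a function $z$;
\item $\pi$ maps $W$ to the chart $(X_0\ne0)$, and is an open immersion on $W\setminus E$;
\item $z^{1-A(E)}\pi^*dx$ generates the canonical bundle of $W$.
\end{itemize}
There are regular functions $f_i$ and $g_t$ on $W$ such that:
$$
\pi^*(X_i/X_0)=z^{u_i}f_i\quad\mbox{and}\quad\pi^*G_t(1,x)=z^{\wt_uG_t+j}\,g_t.
$$
Condition \eqref{adapted} says that, for each integer $n$, the restrictions to $E$ of the $f_i$ with $u_i=n$ are linearly independent. This is witnessed by the non-vanishing of the determinant of their values at suitable points of $E(k)$.

All these data, together with the coordinates $Y_i$, are defined over a finitely generated subring $B$ of $k$. After inverting an element of $B$, we may assume that $W$ and $E$ have integral geometric fibers over $B$, and that the properties listed above hold in every geometric fiber. We may also assume that the following are units of $B$: the determinants just mentioned, the determinant of the change of coordinates, the nonzero coefficients of the $G_t$ in the $X_i$, and the nonzero coefficients of $P$ in the $Y_i$.

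Take the geometric fiber at a closed point of $\mathrm{Spec}\,B$. We obtain a divisor over a projective space of positive characteristic, with the same $A(E)$ and the same $u$. The reduction of $P$ lies in the corresponding space $J_{j,m}$ and has the same exponent $\nu$. The first case applies.
\end{proof}

\begin{lemma}\label{LemWeights}
There exists $w\in\R_{\ge0}^{N+1}$ such that:
\begin{enumerate}
\item $2w_0+w_1+\dots+w_N=a$;
\item $j\le w\cdot\nu(P)$ for all $j,m\in\N$ and all nonzero $P\in J_{j,m}$;
\item $s\le w_0+w_1+\dots+w_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the compact convex set of the $w\in\R_{\ge0}^{N+1}$ which satisfy (1). The upper bound in Lemma \ref{LemLeading} is $\max_{w\in\Sigma}w\cdot\nu$.

Consider finitely many nonzero forms $P_t\in J_{j_t,m_t}$. By \eqref{mult} and Lemma \ref{LemLeading}, applied to $\prod_tP_t^{\lambda_t}$, we have:
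$$
\max_{w\in\Sigma}\ \sum_t\lambda_t\,\big(w\cdot\nu(P_t)-j_t\big)\ge0
$$
for all non-negative integers $\lambda_t$. By homogeneity and continuity, this holds for all non-negative real numbers $\lambda_t$. The minimax theorem for bilinear functions on a product of simplices then provides $w\in\Sigma$ such that $w\cdot\nu(P_t)\ge j_t$ for every $t$. Since $\Sigma$ is compact, some $w\in\Sigma$ satisfies all the inequalities in (2) at once.

The dimension of a subspace of $R_m$ is the number of values taken by $\nu$ on its nonzero elements. With the bases of Lemma \ref{LemBasis}, we deduce from (2) that:
$$
\#\{G\in\mathcal B_m:e(G)\ge j\}\le\dim J_{j,m}\le\#\{\nu\in\N^{N+1}:|\nu|=m,\ w\cdot\nu\ge j\}.
$$
Summing over $j\ge1$ gives $\sum_{G\in\mathcal B_m}e(G)\le\sum_{|\nu|=m}w\cdot\nu$. Now (3) follows from Lemma \ref{LemBasis} and \eqref{average}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{KeyProp}]
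Choose the coordinates $Y_i$ so that the given point is $[1:0:\dots:0]$, and let $w$ be as in Lemma \ref{LemWeights}. By (1), we have $w_0\le a/2$. By (1) and (3), we have $w_0\le a-s=b$. Thus $0\le w_0\le\rho$.

The exponent $\nu:=\nu(\ini_uG)$ satisfies $\nu_0=m-\mu$ and $\nu_1+\dots+\nu_N=\mu$. Moreover $w_i\le a-2w_0$ for $i\ge1$, and $\ini_uG$ belongs to $J_{e(G),m}$. So (2) gives:
$$
e(G)\le(m-\mu)\,w_0+\mu\,(a-2w_0)=(m-3\mu)\,w_0+\mu\,a.
$$
Since $m-3\mu\ge0$, this implies \eqref{KeyIneq}.
\end{proof}

\subsection{} We shall use Proposition \ref{KeyProp} through the following consequence.

\begin{corollary}\label{CorKey}
\begin{enumerate}
\item Every nonzero form $G$ satisfies $e(G)\le\rho\,\deg G$. In particular $s\le(N+1)\,b$, and $\ord_E=\wt_u$ when $b=0$.
\item If $\ini_uF$ is not a power of an irreducible quadratic form, for instance if $d$ is odd, then:
$$
e(F)\le(d-3)\,\rho+a.
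$$
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Proposition \ref{KeyProp} at a point where $\ini_uG$ does not vanish, and then use Lemma \ref{LemBasis}.

For (2), suppose first that $\ini_uF$ is a product of linear forms. Then $e(\ini_uF)=0$, and $\ord_E(F-\ini_uF)>\wt_uF$. Hence $e(F)=0$, and the inequality holds because $a\ge2\rho\ge0$.

Otherwise the reduced hypersurface underlying $(\ini_uF=0)$ has degree at least $3$. So some irreducible factor of $\ini_uF$ has multiplicity $\mu$ with $1\le\mu\le d/3$. At a general point of the corresponding component, $\ini_uF$ has multiplicity $\mu$. Proposition \ref{KeyProp} and Part (1) give:
$$
e(F)\le d\rho+\mu\,(a-3\rho)\quad\mbox{and}\quad e(F)\le d\rho.
$$
The average of these inequalities with weights $1/\mu$ and $1-1/\mu$ is the required one.
\end{proof}

\section{Proof of Theorems \ref{MainThm} and \ref{ThmLct}, and complements}\label{secProof}

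\subsection{Proof of Theorem \ref{MainThm}}

\subsubsection{} We first show that, for every hypersurface $H$, every divisor $E$ with linear part $u$, and every $c\ge0$:
\begin{equation}\label{master}
\beta_c(E)\ge c\,h(u)+\Big(1-\frac{c}{c_{N,d}}\Big)\,b.
\end{equation}
By \eqref{decomp}, it is enough to prove:
\begin{equation}\label{goal}
e(F)\le\frac{d\,s}{N+1}+\frac{b}{c_{N,d}}.
\end{equation}
Since $a=s+b$, for every $\theta\in[0,1/2]$ we have:
\begin{equation}\label{theta}
\rho\le2\theta\cdot\frac a2+(1-2\theta)\,b=\theta s+(1-\theta)\,b.
\end{equation}
With $\theta=1/(N+1)$, Corollary \ref{CorKey} (1) gives:
\begin{equation}\label{evencase}
e(F)\le d\rho\le\frac{d\,s}{N+1}+\frac{Nd}{N+1}\,b.
\end{equation}
This is \eqref{goal}, unless $d$ is odd and $d\ge N+1$.

In the latter case, since $N\ge2$, we have $0\le d/(N+1)-1\le(d-3)/3$. So we may choose $\theta\in[0,1/3]$ with $(d-3)\theta=d/(N+1)-1$. Corollary \ref{CorKey} (2) and \eqref{theta} give:
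$$
e(F)\le(d-3)\big(\theta s+(1-\theta)b\big)+s+b=\frac{d\,s}{N+1}+\frac{Nd-N-1}{N+1}\,b.
$$
This is \eqref{goal} again.

\subsubsection{} We prove Parts (1) and (2). If $c>0$ and $(\PP^N_k,cH)$ is K-semistable (resp. uniformly K-stable), then $H$ is semistable (resp. stable) by \eqref{toric} and Proposition \ref{HM}.

Conversely, assume that $H$ is semistable and that $0<c\le c_{N,d}$. Then $h(u)\ge0$, and $b\ge\rho\ge0$ by Proposition \ref{KeyProp}. So \eqref{master} shows that $\beta_c(E)\ge0$ for every $E$.

Assume that $H$ is stable and that $0<c<c_{N,d}$. In given coordinates, $h$ extends to a rational piecewise linear function on the simplex $\{u\in\R^{N+1}_{\ge0}:u_0=0,\ |u|=1\}$. Its minimum is attained at a rational point, and so is positive. This function depends only on the set of monomials which occur in $F$, and there are finitely many such sets. Hence there is $\eta_0>0$, independent of the coordinates, such that $h(u)\ge\eta_0|u|/(N+1)$ whenever $u_0=0$. By Corollary \ref{CorKey} (1), we have:
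$$
S(E)=\frac{|u|+s}{N+1}\le\frac{|u|}{N+1}+b.
$$
Therefore \eqref{master} gives $\beta_c(E)\ge\min(c\,\eta_0,\ 1-c/c_{N,d})\,S(E)$ for every $E$.

\subsubsection{}\label{examples} We prove Part (3). Let $Q$ define a smooth quadric, and let $L$ define a hyperplane which meets it transversally. We take:
$$
F:=Q^{d/2}\quad\mbox{if $d$ is even},\qquad F:=Q^{(d-1)/2}L\quad\mbox{if $d$ is odd and $d\ge N+1$}.
$$
Smooth quadrics are semistable in any characteristic \cite[1.2.1]{Mordant23}. So, for all coordinates and all weights $u$:
\begin{equation}\label{wtQ}
\wt_uQ\le\frac{2|u|}{N+1}.
\end{equation}
This shows that $Q^{d/2}$ is semistable.

In the odd case, let $X_i$ be a variable of least weight among those which occur in $L$. Eliminating $X_i$ from $Q$ by means of the equation $L=0$ does not lower the weight, and yields a smooth quadric in the other $N$ variables. Hence $\wt_uQ\le2(|u|-u_i)/N$, that is:
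$$
\wt_uL+\frac N2\,\wt_uQ\le|u|.
$$
Adding $(d-N-1)/2$ times \eqref{wtQ}, we obtain $\wt_uF\le d|u|/(N+1)$. So $F$ is semistable in this case too.

Let $E$ be the quadric $(Q=0)$. The forms of degree $m$ and of order at least $j$ along $E$ are those of $Q^jR_{m-2j}$, and therefore $S(E)=1/(2N+2)$. Moreover $A(E)=1$ and $\ord_EF=\lfloor d/2\rfloor$. In both cases we find:
$$
\beta_c(E)=\frac12-c\,\Big(\Big\lfloor\frac d2\Big\rfloor-\frac{d}{2(N+1)}\Big)=\frac12\Big(1-\frac c{c_{N,d}}\Big).
$$
This completes the proof of Theorem \ref{MainThm}.

\subsection{Proof of Theorem \ref{ThmLct}}

The upper bound holds by definition. Let $E$ be a divisor over $\PP^N_k$. Since $\rho\le a/2$, Corollary \ref{CorKey} gives $e(F)\le\lfloor d/2\rfloor\,a$; we use Part (1) for even $d$ and Part (2) for odd $d$. Moreover $|u|\ge I(\PP^N_k,H)\,\wt_uF$. Therefore:
$$
A(E)=|u|+a\ge I(\PP^N_k,H)\,\wt_uF+\frac{e(F)}{\lfloor d/2\rfloor}\ge\min\Big(I(\PP^N_k,H),\frac1{\lfloor d/2\rfloor}\Big)\,\ord_EF.
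$$
This is the lower bound. If $H$ is semistable, then $I(\PP^N_k,H)\ge(N+1)/d\ge3/d\ge1/\lfloor d/2\rfloor$, and \eqref{lctss} follows. The hypersurfaces in \ref{examples} have a component of multiplicity $\lfloor d/2\rfloor$, so they attain this bound.

\subsection{Complements}

\subsubsection{} For even $d$, the multiple quadric is the only obstruction met at $c=c_{N,d}$.

\begin{proposition}
Let $H$ be semistable and let $c=(N+1)/(Nd)$. Let $E$ be a divisor with $\beta_c(E)=0$. Then either $E$ is a weighted blow-up $E_u$ with $h(u)=0$, or $d$ is even and the closure of the $\SL_{N+1}(k)$-orbit of $F$ contains a form $Q^{d/2}$, where $Q$ defines a smooth quadric.
\end{proposition}

\begin{proof}
By \eqref{decomp} and \eqref{evencase}, we have $h(u)=0$, and both inequalities in \eqref{evencase} are equalities. If $b=0$, then $\ord_E=\wt_u$ by Corollary \ref{CorKey} (1).

Assume that $b>0$. Equality in \eqref{theta} with $0<\theta<1/2$ forces $\rho=b=a/2$. Thus $e(F)=d\rho>(d-3)\rho+a$. By Corollary \ref{CorKey} (2), $\ini_uF$ is of the form $Q^{d/2}$. As $h(u)=0$, it lies in the closure of the orbit of $F$, and so is semistable. A singular quadric is a cone, hence is unstable. Therefore $Q$ defines a smooth quadric.
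\end{proof}

\subsubsection{} Theorem \ref{MainThm} applies to non-reduced hypersurfaces, hence to effective $\Q$-divisors. Such a divisor $\Delta$ on $\PP^N_k$, of degree at most $1+1/N$, defines a K-semistable pair if and only if its integral multiples are semistable, and the bound $1+1/N$ is optimal.

When $F$ is a product of linear forms, we have $e(F)=0$. Since $s\ge0$ by Lemma \ref{LemBasis} and $b\ge0$, formula \eqref{decomp} gives $\beta_c(E)\ge c\,h(u)$ for every $c\ge0$. This recovers, in any characteristic, the K-semistability criterion of \cite{Fujita21}.

\subsubsection{}\label{oddFano} Suppose that $d$ is odd and that $5\le d\le N$. Let $Q$ and $G$ define a smooth quadric and a smooth cubic. Weights are additive, so $F:=Q^{(d-3)/2}G$ is semistable. For $E=(Q=0)$, the computation of \ref{examples} gives $2\beta_c(E)=1-c\,(Nd-3N-3)/(N+1)$. The largest constant for which Theorem \ref{MainThm} (1) holds therefore lies between:
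$$
\frac{N+1}{Nd}\quad\mbox{and}\quad\frac{N+1}{Nd-3N-3}.
$$
We do not know its exact value.

\section{Appendix: K-moduli and degenerations of projective space}\label{secApp}

\subsection{Results from the theory of K-stability}

In this section $k=\C$. We refer to \cite{Xu25} for the terminology, and we use the following facts about log Fano pairs.

\begin{enumerate}[(a)]
\item A non-trivial special test configuration is induced by a divisor $E$ over the pair. Its central fiber is the $\mathrm{Proj}$ of the graded ring associated to $\ord_E$, with the boundary defined by initial forms. Its Futaki invariant is a positive multiple of $\beta(E)$ (\cite{Fujita19}, \cite{Li17}).

\item For a K-semistable pair, the central fiber of a special test configuration with vanishing Futaki invariant is K-semistable. Up to isomorphism, exactly one of these central fibers is K-polystable; it is called the K-polystable degeneration of the pair. If the pair is K-polystable, all these central fibers are isomorphic to it \cite{LWX21}.

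\item K-semistability is an open condition in $\Q$-Gorenstein families \cite{BLX22}.

\item If two $\Q$-Gorenstein families of K-semistable pairs over a smooth pointed curve are isomorphic away from the marked point, then their special fibers have the same K-polystable degeneration \cite[Theorem 1.1]{BX19}.

\item A pair is K-polystable if and only if it has a weak K\"ahler--Einstein metric; see \cite[Theorem 1.6]{LXZ22} and the references there.
\end{enumerate}

\subsection{Proof of Corollary \ref{CorModuli}}

We have $cd<c_{N,d}\,d\le N+1$. So, by Theorem \ref{MainThm}, $(\PP^N,cH)$ is a K-semistable log Fano pair exactly when $H$ is semistable. Assume that this is the case.

Let $E$ be a divisor with $\beta_c(E)=0$. By \eqref{master}, we have $b=0$ and $h(u)=0$. By Corollary \ref{CorKey} (1), we then have $\ord_E=\wt_u$. In view of (a) and (b), this proves:
\begin{itemize}
\item[$(*)$] the K-polystable degeneration of $(\PP^N,cH)$ is a pair $(\PP^N,cH')$, where $H'$ is defined by a form in the closure of the $\SL_{N+1}(\C)$-orbit of $F$.
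\end{itemize}

If $H$ is polystable, this orbit is closed, and $(*)$ shows that $(\PP^N,cH)$ is K-polystable. Conversely, assume that $(\PP^N,cH)$ is K-polystable. Some one-parameter subgroup of $\SL_{N+1}(\C)$ degenerates $F$ to a nonzero form with closed orbit, which defines a polystable hypersurface $H''$. This test configuration is special, since $(\PP^N,cH'')$ is log Fano, and its Futaki invariant vanishes by \eqref{toric}. By (b), $H$ is projectively equivalent to $H''$. Together with (e), this proves Part (1).

For Part (2), the hypersurfaces $H_t$ are semistable for general $t$, by (c) and Theorem \ref{MainThm}. We shrink the curve and make a finite base change. Semistable reduction in geometric invariant theory \cite[Lemma 5.3]{Mumford77} then extends the family over the punctured curve to a family of hypersurfaces with a semistable special fiber $H_0$. By Theorem \ref{MainThm}, (d) and $(*)$, the K-polystable degeneration of $(Y,cD)$ has underlying variety $\PP^N$. So $Y$ is the general fiber of a flat projective family with special fiber $\PP^N$. Since $\PP^N$ is rigid, $Y\simeq\PP^N$.

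\subsection{Proof of Corollary \ref{CorGap}}

Recall that $\delta(Y)=\inf_EA_Y(E)/S_Y(E)$, where $S_Y(E)$ is the mean order along $E$ for the polarization $-K_Y$.

Assume that $\delta(Y)>1-1/N$, and choose a rational number $\tau$ with $\max(0,1-\delta(Y))<\tau<1/N$. Let $m$ be large and divisible, and let $D$ be a general member of $|-mK_Y|$. By Bertini's theorem the pair $(Y,D)$ is log canonical, so that $\ord_ED\le A_Y(E)$ for every $E$. With $c:=\tau/m$, we get:
$$
A_Y(E)-c\,\ord_ED\ge(1-\tau/m)\,\delta(Y)\,S_Y(E)\ge(1-\tau)\,S_Y(E)
$$
as soon as $m$ is large enough. Since $-(K_Y+cD)\sim_\Q-(1-\tau)K_Y$, the pair $(Y,cD)$ is K-semistable.

By Serre vanishing, $D$ extends to the total space of the smoothing near $Y$. On the nearby fibers it gives hypersurfaces of degree $d=m(N+1)$ in $\PP^N$. Moreover:
$$
c<\frac1{Nm}=\frac{N+1}{Nd}\le c_{N,d}.
$$
By Corollary \ref{CorModuli} (2), $Y\simeq\PP^N$. This proves the inequality.

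Finally let $Y=(Q=0)\subset\PP(1^{N+1},2)$, and let $Z$ be the coordinate of weight $2$. Put $c:=c_{N,2}=(N+1)/(2N)$. The family $(Q=tZ)$, with the boundary $c\,(Z=0)$, is the special test configuration of $(\PP^N,c\,(Q=0))$ induced by the quadric $E=(Q=0)$. This pair is K-semistable by Theorem \ref{MainThm}, and $\beta_c(E)=0$ by \ref{examples}. By (b), the pair $(Y,c\,(Z=0))$ is K-semistable. Since $c\,(Z=0)\sim_\Q-K_Y/N$, it follows that $A_Y\ge(1-1/N)\,S_Y$. As $Y$ is singular, we conclude that $\delta(Y)=1-1/N$.

\begin{thebibliography}{HMTW08}

\bibitem[ADL23]{ADL23} K. Ascher, K. DeVleming, Y. Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. 232 (2023).

\bibitem[ADL24]{ADL24} K. Ascher, K. DeVleming, Y. Liu, \emph{Wall crossing for K-moduli spaces of plane curves}, Proc. London Math. Soc. 128 (2024).

\bibitem[BJ20]{BJ20} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

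\bibitem[BLX22]{BLX22} H. Blum, Y. Liu, C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem[BX19]{BX19} H. Blum, C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[BC11]{BC11} S. Boucksom, H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem[BK05]{BK05} M. Brion, S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[dFEM04]{dFEM04} T. de Fernex, L. Ein, M. Musta\c t\u a, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. 13 (2004).

\bibitem[Fuj19]{Fujita19} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[Fuj21]{Fujita21} K. Fujita, \emph{K-stability of log Fano hyperplane arrangements}, J. Algebraic Geom. 30 (2021).

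\bibitem[GMS21]{GMS21} P. Gallardo, J. Martinez-Garcia, C. Spotti, \emph{Applications of the moduli continuity method to log K-stable pairs}, J. London Math. Soc. 103 (2021).

\bibitem[HW02]{HW02} N. Hara, K.-i. Watanabe, \emph{F-regular and F-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).

\bibitem[He25]{He25} X. He, \emph{Several sufficient conditions for projective hypersurfaces to be GIT (semi)stable}, arXiv:2510.03695.

\bibitem[HP24]{HP24} A. H\"oring, T. Peternell, \emph{Klt degenerations of projective spaces}, arXiv:2403.05250.

\bibitem[HMTW08]{HMTW08} C. Huneke, M. Musta\c t\u a, S. Takagi, K.-i. Watanabe, \emph{F-thresholds, tight closure, integral closure, and multiplicity bounds}, Michigan Math. J. 57 (2008).

\bibitem[Lee08]{Lee08} Y. Lee, \emph{Chow stability criterion in terms of log canonical threshold}, J. Korean Math. Soc. 45 (2008).

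\bibitem[Li17]{Li17} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem[LWX21]{LWX21} C. Li, X. Wang, C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem[LX26]{LiuXu26} K. Liu, H. Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu, Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

\bibitem[Mor23]{Mordant23} T. Mordant, \emph{A note on the semistability of singular projective hypersurfaces}, arXiv:2312.09774.

\bibitem[Mum77]{Mumford77} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem[MFK94]{MFK94} D. Mumford, J. Fogarty, F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

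\bibitem[Par25]{Park25} S. G. Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal exponent}, arXiv:2510.14352.

\bibitem[Xu25]{Xu25} C. Xu, \emph{K-stability of Fano varieties}, New Math. Monogr. 50, Cambridge University Press, 2025.

\bibitem[Zho]{Zhou} C. Zhou, \emph{Log K-stability of GIT-stable divisors on Fano varieties}, arXiv preprint.

\end{thebibliography}

\end{document}
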